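\documentclass[12pt,a4paper]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{mathtools,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lmm}[thrm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfntn}[thrm]{Definition}
\newtheorem{rmrk}[thrm]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\hn}{\widehat{\nabla}}
\newcommand{\dS}{\operatorname{div}_{\Sigma}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}

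\begin{document}
\title{One wall actuator controls the incompressible Navier--Stokes system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the incompressible Navier--Stokes system with no-slip walls in a smooth bounded domain of dimension two or three. The wall is at rest, except on an arbitrarily small patch where it slides with velocity $\gamma(t)a(x)$. The tangential profile $a$ is fixed, and the scalar function $\gamma$ is the only control. For a generic continuous profile, we prove global approximate controllability in any time and for any viscosity. Smooth trajectories can even be reached exactly, in a weighted norm, by controls that are smooth before the terminal time. If the profiles are required to be smooth, two explicit actuators give approximate controllability in the plane, and three in space. The idea is to oscillate the wall so that its boundary layer imposes a prescribed mean velocity on the surrounding fluid. This reduces the problem to the recently solved one with unrestricted boundary controls, and answers the version of Agrachev's problem in which the fluid is accessible only through its wall.
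\end{abstract}

\noindent\textbf{Keywords:} approximate controllability, boundary controls, degenerate controls, Navier--Stokes equations, no-slip condition, steady streaming

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}
A device that manipulates a flow is usually mounted on the wall of the container. It covers a small part of that wall, its shape is fixed when it is built, and only its intensity can be varied in time. The mathematical theory of global controllability asks for considerably more: either a force acting inside the fluid, or a boundary velocity that can be chosen freely at every point of a patch. This article shows that neither is needed.

We establish the global approximate controllability of two- and three-dimensional viscous fluids by a single scalar input, which multiplies a fixed tangential velocity profile on an arbitrarily small part of the wall. No fluid enters or leaves the container, the remaining wall is at rest, and there is no restriction on the size of the data, the viscosity, or the control time.

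\subsection{The controllability problem}
Let $D\subset\R^d$, $d\in\{2,3\}$, be a bounded connected open set with smooth boundary $\Sigma$, and let $\Gamma\subset\Sigma$ be nonempty and relatively open. The velocity $u$ and the pressure $p$ obey
\begin{equation}\label{eq:NS}
\partial_tu-\nu\Delta u+(u\cdot\nabla)u+\nabla p=f,\quad \nabla\cdot u=0,\quad u|_\Sigma=b,\quad u(0)=u_0,
\end{equation}
where $\nu>0$ is the viscosity and $f$ is a known force. We seek boundary values of the form
\begin{equation}\label{eq:finite}
b(t,x)=\gamma_1(t)a_1(x)+\dots+\gamma_N(t)a_N(x).
\end{equation}
The actuators $a_1,\dots,a_N$ are tangent to $\Sigma$, vanish outside $\Gamma$, and may depend only on $D$ and $\Gamma$. The controls are $\gamma_1,\dots,\gamma_N$.

This problem combines two well-known ones. J.-L.~Lions \cite{Lions} asked about global controllability by localized controls in the presence of no-slip walls. Agrachev \cite[Section 7]{Agrachev} asked whether, on the torus, a localized body force can be restricted to a finite-dimensional space that is independent of the viscosity.

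\subsection{Notations}
We write $n$ for the inward unit normal of $\Sigma$ and $y=\operatorname{dist}(x,\Sigma)$. The gradient, divergence, and covariant derivative on $\Sigma$ are $\nabla_\Sigma$, $\dS$, and $\nabla^\Sigma$. The spaces $V$ and $L^4_\sigma$ are the closures in $H^1$ and $L^4$ of the smooth, compactly supported, divergence-free fields in $D$, and $\|\cdot\|$ is the norm of $L^2(D)$. Finally, $\cC(\Gamma)$ is the Banach space of continuous tangent fields on $\Sigma$ that vanish outside $\Gamma$, with the supremum norm $\|\cdot\|_\infty$. Its smooth elements are dense.

\subsection{Main results}
For continuous tangential boundary values, solutions are understood in the class $C([0,T];L^4_\sigma)$, in which they are unique; see Section~\ref{sec:mild}.

\begin{thrm}\label{thm:one}
There is a dense $G_\delta$ set $\cG\subset\cC(\Gamma)$ such that the following holds for all $a\in\cG$, $\nu>0$, $T>0$, $f\in C^\infty([0,T]\times\overline D;\R^d)$, and $u_0\in V$.
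\begin{enumerate}[\rm(i)]
\item For any $u_1\in V$ and $\delta>0$, there exists $\gamma\in C_c^\infty((0,T);\R)$ such that the solution to \eqref{eq:NS} with $b=\gamma a$ exists on $[0,T]$ and satisfies
\[
\|u(T)-u_1\|_{H^1}<\delta.
\]
\item Let $\overline u\in C^\infty([0,T]\times\overline D;\R^d)$ solve \eqref{eq:NS} with $b=0$ and any initial state. There exists $\gamma\in C^\infty([0,T);\R)$ such that the solution to \eqref{eq:NS} with $b=\gamma a$ exists on $[0,T)$ and satisfies
\[
\lim_{t\uparrow T}\|y\,(u(t)-\overline u(t))\|=0.
\]
\end{enumerate}
\end{thrm}

The profiles in Theorem~\ref{thm:one} are merely continuous, and the proof uses their fine structure. With $d$ actuators instead of one, smooth and explicit profiles suffice.

\begin{thrm}\label{thm:smooth}
There are smooth tangent fields $a_1,\dots,a_d$ with compact support in $\Gamma$, given in \eqref{eq:actuators}, with the following property. For all $\nu,T,f,u_0,u_1,\delta$ as above, there exist $\gamma_1,\dots,\gamma_d\in C_c^\infty((0,T);\R)$ such that the solution to \eqref{eq:NS}--\eqref{eq:finite} exists on $[0,T]$, is smooth for $t>0$, and satisfies $\|u(T)-u_1\|_{H^1}<\delta$.
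\end{thrm}

\begin{rmrk}
In Theorem~\ref{thm:one}(ii), we do not claim that the control or the energy of $u$ stays bounded as $t\uparrow T$. The weight $y$ discounts the boundary layers.
\end{rmrk}

\begin{rmrk}
The substitution $u(t)=\nu v(\nu t)$ preserves the form \eqref{eq:finite}. As $T$ and the data are arbitrary, we take $\nu=1$ from now on.
\end{rmrk}

\subsection{Methodology}
We prove that the actuators can imitate every smooth boundary control on some patch of $\Gamma$. Both theorems then follow from the recent solution of Lions' problem, which is quoted as Theorem~\ref{thm:Lions} and is the only controllability result that we use. The ingredients are:
\begin{itemize}
\item boundary layer expansions showing that a rapidly oscillating wall acts on the bulk of the fluid like a slowly sliding one (Section~\ref{sec:layers});
\item travelling waves that pump fluid along the wall, and so imitate blowing and suction (Section~\ref{sec:flux});
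\item a cubic streaming effect, by which the frequency of $\gamma$ selects one spatial scale of $a$ (Section~\ref{sec:cubic});
\item an Agrachev--Sarychev type saturation on the boundary, in which quadratic streaming plays the part of the convective term (Section~\ref{sec:quadratic}).
\end{itemize}
Let us explain the third item. If a smooth profile $a_0$ oscillates with amplitude $A$ and frequency $\eps^{-2}$, the induced mean slip has size $A^2\eps^2$. Its shape and sign are dictated by $a_0$, so it is of little use for control. Now add to $a_0$ a small ripple of wavelength $\eps$. The Stokes layer of $a_0$ tilts the eddies of the ripple, which produces a mean slip of size $A^3\eps^2$. This slip is odd in $\gamma$, and its shape is set by the envelope of the ripple. For $A\sim\eps^{-2/3}$ it is of order one, while the quadratic slip tends to zero. A generic continuous profile contains ripples with a dense set of envelopes at arbitrarily fine scales.

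\subsection{Related literature}
Controllability by finitely many Fourier modes goes back to Agrachev and Sarychev \cite{AS1,AS2}, and to Shirikyan \cite{Shirikyan} in three dimensions. Nersesyan and Rissel \cite{NR} obtained localized forces on $\mathbb T^2$ with four scalar controls and time-dependent profiles. They asked whether the profiles can be made stationary and how physical boundaries can be treated. Rissel \cite{Rissel} found finite-dimensional localized controls for the Boussinesq system, and Buffe, Duca, and Parada \cite{BDP} solved Agrachev's problem on $\mathbb T^2$ and $\mathbb T^3$ with $8$ and $24$ profiles. All these works use body forces on a torus.

For Navier slip conditions, global results with infinite-dimensional controls are due to Coron \cite{Coron} and to Coron, Marbach, and Sueur \cite{CMS}. The no-slip case was settled in recent preprints by Huang, Liu, and Zhuo \cite{HLZ} and by Liao, L\"u, Wang, and Zhang \cite{LLWZ}. The latter work needs only normal boundary velocities. Huang, Liu, Zhang, and Zhuo \cite{HLZZ} allow any prescribed line field when $d=3$, including tangential ones. In these works a ``scalar control'' is a free function of both $t$ and $x$.

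Several of our tools come from elsewhere. Steady streaming is classical; see \cite{Riley,IM}, and \cite{BB} for a formal slip law that contains Lemma~\ref{lem:quadratic}. Transport by waves on a sheet goes back to Taylor \cite{Taylor}. The slip law for real amplitudes is used for control in \cite{LLWZ}, where the oscillation is also spread over lacunary frequencies so that Hardy's inequality applies; see also \cite{HLZ}. In \cite{HLZZ}, cubic interactions of freely chosen boundary harmonics produce effective shear and normal flux through the first two moments of the stress. For other parabolic equations with a scalar input, signed quadratic drifts were found by Marbach \cite{Marbach}, while Beauchard and Marbach \cite{BM} designed nonlinearities for which different frequencies recover infinitely many directions. What is new here is the reduction to a fixed profile in Section~\ref{sec:cubic} and the boundary saturation in Section~\ref{sec:quadratic}.

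We leave two questions open. Is there a single smooth actuator? Can Theorem~\ref{thm:one}(ii) be achieved with $\gamma\in L^2(0,T)$?

\subsection{Organization of this article}
Section~\ref{sec:flows} collects stability estimates, and Section~\ref{sec:layers} constructs the boundary layers. Normal velocities are eliminated in Section~\ref{sec:flux}. Tangential controls are reduced to one continuous actuator in Section~\ref{sec:cubic} and to $d$ smooth ones in Section~\ref{sec:quadratic}. The main results are deduced in Section~\ref{sec:proof}.

\section{Boundary-driven flows: well-posedness and stability}\label{sec:flows}
Throughout, $I=[t_0,t_1]$ is a compact interval, $I^\circ$ is its interior, and the force is smooth.

\subsection{Continuous tangential boundary values}\label{sec:mild}
Let $\mathbb P$ be the Leray projector and $S(t)$ the Stokes semigroup. For a continuous tangent field $e$, define $\cK(t)e\in L^4_\sigma$ by
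\[
\int_D\cK(t)e\cdot\psi=\int_\Sigma e\cdot\partial_nS(t)\mathbb P\psi,\qquad\psi\in L^{4/3}(D;\R^d).
\]
By \cite{Giga}, $\|S(t)\mathbb P\psi\|_{W^{j,4/3}}\le Ct^{-j/2}\|\psi\|_{L^{4/3}}$ for $j=1,2$. Moreover, $\|\nabla\phi\|$ and $\|\nabla\phi\|_{L^{4/3}(\Sigma)}$ are bounded by $C\|\phi\|_{W^{1,4/3}}^{1/4}\|\phi\|_{W^{2,4/3}}^{3/4}$. Duality gives, as in \cite[Section 2.1]{HLZZ},
\begin{equation}\label{eq:kernel}
\|\cK(t)e\|_{L^4}\le Ct^{-7/8}\|e\|_\infty,\qquad\|S(t)\mathbb P\,\nabla\cdot\Xi\|_{L^4}\le Ct^{-7/8}\|\Xi\|.
\end{equation}
A solution with continuous tangential boundary value $b$ is a function $u\in C(I;L^4_\sigma)$ such that
\begin{equation}\label{eq:mild}
u(t)=S(t-t_0)u(t_0)+(\cK*b)(t)+\int_{t_0}^tS(t-s)\mathbb P\big(f-\nabla\cdot(u\otimes u)\big)(s)\dd s,
\end{equation}
where $(\cK*b)(t)=\int_{t_0}^t\cK(t-s)b(s)\dd s$. By \eqref{eq:kernel}, solutions are unique and exist as long as their $L^4$ norm stays bounded. Classical solutions satisfy \eqref{eq:mild}.

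Since $4>d$, the usual regularity theory applies; see \cite{FGS,Temam}. If $b$ is smooth, then $u$ is smooth on $(t_0,t_1]\times\overline D$. Each of its derivatives is bounded in terms of $|I|$, the distance to $t_0$, the norm $\|u\|_{C(I;L^4)}$, and finitely many derivatives of $b$ and $f$.

\begin{lmm}\label{lem:L4}
For any $R,\delta>0$ there is $\rho>0$, independent of the force, with the following property. Let $u$ solve \eqref{eq:mild} with $|I|+\|u\|_{C(I;L^4)}\le R$. If
\[
\|v_0-u(t_0)\|_{L^4}+\|\cK*(\widetilde b-b)\|_{C(I;L^4)}<\rho,
\]
then the solution $v$ with data $v_0,\widetilde b$ exists on $I$, and $\|v-u\|_{C(I;L^4)}<\delta$.
\end{lmm}
\begin{proof}
As long as $\|v-u\|_{L^4}\le1$, the bounds \eqref{eq:kernel} yield
\[
\|(v-u)(t)\|_{L^4}\le C\rho+C(2R+1)\int_{t_0}^t(t-s)^{-7/8}\|(v-u)(s)\|_{L^4}\dd s.
\]
The claim follows from the singular Gr\"onwall inequality.
\end{proof}
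In particular, the lemma applies when $\widetilde b-b$ is uniformly small.

\subsection{Comparing classes of controls}
A \emph{flow} is a solution $u\in C(I;L^4)$ whose boundary value vanishes near $t_0$ and $t_1$ and is either continuous and tangential, or smooth. In the second case $u$ is a smooth solution for $t>t_0$. For an open set $\cO\subset\Sigma$ and a linear space $E$ of tangent fields, we use these classes of boundary values:
\begin{itemize}
\item $\cA(\cO)$, the fields in $C_c^\infty(I^\circ\times\cO;\R^d)$ with zero flux through $\Sigma$ at each time;
\item $\cT(\cO)$, the tangential elements of $\cA(\cO)$;
\item $\cB(E)$, the finite sums of terms $h(t)e$ with $h\in C_c^\infty(I^\circ)$ and $e\in E$.
\end{itemize}

\begin{dfntn}\label{def:track}
A class \emph{reproduces} a flow $u$ if, for every $\delta>0$, there is a flow $v$ with boundary value in this class, and with the same interval, force, and initial state as $u$, such that $\|(v-u)(t_1)\|_{L^4}<\delta$. It \emph{tracks} $u$ if one can also achieve $\sup_I\|y(v-u)\|<\delta$. It reproduces (tracks) a second class if it reproduces (tracks) all flows with boundary values in that class.
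\end{dfntn}

\begin{rmrk}\label{rem:H1}
Both relations between classes are transitive. For the classes above, the terminal $L^4$ norm can be replaced by the $H^1$ norm. Indeed, apply the definition on a slightly shorter interval and continue with zero boundary value. At time $t_1$, the approximating flows converge in $L^4$ by Lemma~\ref{lem:L4}, and they are bounded in $H^2$ by regularity.
\end{rmrk}

\subsection{Stability in the presence of a thin layer}
Let $C_H$ be the constant in Hardy's inequality $\|w/y\|\le C_H\|\nabla w\|$ on $H^1_0(D)$, and set $c_0=1/(4C_H)$.

\begin{lmm}\label{lem:Hardy}
Let $v_{\rm a}=U+z$ be smooth and divergence-free on $I\times\overline D$, and suppose that it solves the momentum equation in \eqref{eq:NS} up to a residual $\mathcal R$. Assume that
\[
y|z|\le2c_0,\qquad|U|+|\nabla U|+\eps|z|+\eps y|\nabla z|+\eps^{-2}|\mathcal R|\le C_1.
\]
For small $\eps$, the solution $v$ with the initial and boundary values of $v_{\rm a}$ exists on $I$, and $\sup_I\|v-v_{\rm a}\|_{H^1}\le C\eps$. The threshold for $\eps$ and the constant $C$ depend only on $D$, $C_1$, and a bound for $|I|$.
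\end{lmm}
\begin{proof}
The difference $w=v-v_{\rm a}$ is the local strong solution, with values in $V$, to
\[
\partial_tw-\Delta w+(v_{\rm a}\cdot\nabla)w+(w\cdot\nabla)v_{\rm a}+(w\cdot\nabla)w+\nabla\pi=-\mathcal R,\qquad w(t_0)=0.
\]
Integration by parts and Hardy's inequality give
\[
\Big|\int_D(w\cdot\nabla)z\cdot w\Big|=\Big|\int_D(w\cdot\nabla)w\cdot z\Big|\le\tfrac12\|\nabla w\|^2.
\]
Hence $\frac{\rm d}{{\rm d}t}\|w\|^2+\|\nabla w\|^2\le C\|w\|^2+C\eps^4$, and thus $\int\|\nabla w\|^2\dd t\le C\eps^4$. Again by Hardy's inequality, both linear convection terms are bounded in $L^2$ by $C\eps^{-1}\|\nabla w\|$. Testing with $-\mathbb P\Delta w$, we obtain
\[
\tfrac{\rm d}{{\rm d}t}\|\nabla w\|^2\le C\eps^{-2}\|\nabla w\|^2+C\|\nabla w\|^6+C\eps^4.
\]
As long as $\|\nabla w\|\le1$, integration in time yields $\|\nabla w\|^2\le C\eps^2$. For small $\eps$, the solution therefore extends to $I$.
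\end{proof}

\section{Oscillating walls: boundary layer expansions}\label{sec:layers}
In this section, $u$ is a flow with smooth boundary value $b$. All perturbations will vanish near $t_0$. After moving $t_0$ slightly, we may thus assume that $u$ is smooth on $I\times\overline D$.

\subsection{Formal solutions}
Near $\Sigma$, write $x=\sigma+yn(\sigma)$ with $\sigma\in\Sigma$. A \emph{phase} is a smooth function $\varphi$ on an open subset of $\Sigma$ whose gradient $\xi=\nabla_\Sigma\varphi$ has length one. Near any point there is a phase whose gradient at that point is a given unit tangent vector: take the signed arclength if $d=2$, and the signed distance to a curve if $d=3$. Given a phase and a number $\omega>0$, we introduce
\[
\theta=\omega t/\eps^2,\qquad X=\varphi(\sigma)/\eps,\qquad Y=y/\eps,\qquad\hn=\xi\,\partial_X+n\,\partial_Y.
\]
A \emph{layer term} is a smooth function $Z(t,\sigma,\theta,X,Y)$ that is $2\pi$-periodic in $\theta$ and $X$, decays exponentially in $Y\ge0$ with all derivatives, and vanishes for $t$ near $t_0$ and $t_1$. It may depend on $X$ only for $\sigma$ in a compact subset of the domain of $\varphi$. We denote by $Z^n=Z\cdot n$ and $Z^\tau$ its normal and tangential parts, by $[Z]$ its average in $X$, and by $\av Z$ its average in $(\theta,X)$. The value at $Y=0$ is called its trace and is written $Z(0)$.

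We look for the velocity and the pressure as formal series with indices $k\in\frac13\mathbb Z$:
\begin{equation}\label{eq:series}
\sum_{k\ge0}\eps^kU_k(t,\theta,x)+\sum_{k\ge-1}\eps^kZ_k,\qquad\sum_{k\ge0}\eps^{k-2}p_k(t,\theta,x)+\sum_{k\ge-1}\eps^{k-1}\Pi_k.
\end{equation}
Here $Z_k,\Pi_k$ are layer terms, and the outer terms $U_k,p_k$ are smooth and periodic in $\theta$. Terms with other indices are zero, and $\widetilde U_k=U_k-\av{U_k}$. The outer equations are
\begin{equation}\label{eq:outer}
\omega\partial_\theta U_k+\nabla p_k+(\partial_t-\Delta)U_{k-2}+\sum_{i+j=k-2}(U_i\cdot\nabla)U_j=\mathbf 1_{\{k=2\}}f,\qquad\nabla\cdot U_k=0.
\end{equation}
In the remaining terms, we replace the outer functions and the geometric coefficients by their Taylor series in $y=\eps Y$. Then $\nabla$ acts on layer terms as $\eps^{-1}\hn+\sum_{j\in\mathbb N_0}\eps^j\nabla_j$, where the $\nabla_j$ differentiate in $(\sigma,X)$ and have coefficients that are polynomial in $Y$. This gives the layer equations
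\begin{equation}\label{eq:layer}
\omega\partial_\theta Z_k-\hn^2Z_k+\hn\Pi_k+\sum_{i+j=k-1}\big((Z_i+U_i|_\Sigma)\cdot\hn\big)Z_j=G_k,\qquad\hn\cdot Z_k=h_k.
\end{equation}
The sources $G_k,h_k$ involve only terms of index at most $k-1$, and each of their summands contains a layer term.

In normal coordinates one has $J\,\nabla\cdot Z=\dS(J\Lambda Z^\tau)+\partial_y(JZ^n)$, where $J=1$ and $\Lambda=\operatorname{Id}$ on $\Sigma$. Average this identity in $X$. Its first orders, and its integral over $\Sigma\times\R_+$, show that the $X$-averages of the divergence equations up to the index concerned imply
\begin{equation}\label{eq:div}
[Z_k^n]=0\ \ (k<0),\qquad\partial_Y[Z_0^n]=-\dS[Z_{-1}^\tau],\qquad\int_\Sigma[Z_k^n](0)\dd\sigma=0.
\end{equation}

We call \eqref{eq:series} a \emph{formal solution over $u$} if \eqref{eq:outer} and \eqref{eq:layer} hold, $\av{U_0}=u$, all $\widetilde U_k$ vanish near $t_0$ and $t_1$, and all $U_k$ with $k>0$ vanish near $t_0$. Its \emph{boundary value} $b^\eps$ is that of the velocity series truncated at the index $K=12$.

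\begin{lmm}\label{lem:real}
Consider a formal solution over $u$ with $\sup Y|Z_{-1}|\le c_0$ and $b^\eps\in\cA(\Sigma)$. For small $\eps$, there is a flow $v^\eps$ on $I$ with initial state $u(t_0)$ and boundary value $b^\eps$, and
\[
\|(v^\eps-u)(t_1)\|_{L^4}\le C\eps^{1/3},\qquad\|v^\eps\|_{C(I;L^4)}\le C\eps^{-1}.
\]
If $\widetilde U_0=0$, then also $\sup_I\|y(v^\eps-u)\|\le C\eps^{1/3}$. The threshold for $\eps$ and the constant $C$ depend on the series only through bounds for $|I|$ and for finitely many derivatives of $U_k,Z_k,\Pi_k$ with $k\le K$, including their decay.
\end{lmm}
\begin{proof}
Truncate both series at $K$, and multiply the layer terms by a cutoff in $y$ that equals one near $\Sigma$. By Taylor's formula and exponential decay, the momentum equation holds up to $O(\eps^{K-2})$. The divergence is $O(\eps^{K-1})$, with a loss of $\eps^{-1}$ for each space derivative and $\eps^{-2}$ for each time derivative. It has zero integral, because $b^\eps$ has zero flux. We remove it by solving at each time a stationary Stokes problem with prescribed divergence and zero boundary value. This correction is $O(\eps^{K-6})$ in $C^1(I;C^2(\overline D))$, and it changes the residual by $O(\eps^{K-8})$.

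Let $z$ be the sum of the layer terms, and let $U$ be the rest. Since $y|z|\le c_0+O(\eps^{1/3})$, Lemma~\ref{lem:Hardy} applies. It remains to note that $U=u+\widetilde U_0+O(\eps^{1/3})$, that $\|yz\|=O(\eps^{1/2})$, and that $z$ and $\widetilde U_0$ vanish at $t_1$.
\end{proof}

\subsection{The cell problem}
Consider the Stokes system
\begin{equation}\label{eq:cell}
\omega\partial_\theta Z-\hn^2Z+\hn\Pi=G,\qquad\hn\cdot Z=h,\qquad Y>0,
\end{equation}
with exponentially decaying sources. In an orthonormal frame containing $\xi$ and $n$, each Fourier mode in $(\theta,X)$ obeys a system of ordinary differential equations with constant coefficients. Its decaying solutions are as follows.
\begin{enumerate}[(C1)]
\item If the $X$-frequency is nonzero, there is exactly one solution with any prescribed trace.
\item If the $X$-frequency is zero, $Z^n$ and $\Pi$ are found by integrating from $Y=\infty$, and $Z^\tau$ solves a heat equation. The trace of $Z^\tau$ can be prescribed if the $\theta$-frequency is nonzero. The mean $\av{Z^\tau}$ is uniquely determined, with $\av{Z^\tau}(0)=-\int_0^\infty Y\av{G^\tau}\dd Y$.
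\end{enumerate}

One explicit family will be used twice. For $\mu\in\R$, let $\lambda=\lambda_1+\mathrm i\lambda_2=\sqrt{1+\mathrm i\mu}$ with $\lambda_1>0$, and set
\[
\psi_\mu(Y)=\frac{e^{-Y}-e^{-\lambda Y}}{\lambda-1},\qquad\mathsf W_\mu(X,Y)=\re\big(e^{\mathrm iX}(\psi_\mu'\,\xi-\mathrm i\psi_\mu\,n)\big),
\]
where $\psi_0=Ye^{-Y}$. The field $\mathsf W_\mu$ has trace $\cos X\,\xi$ and solves the Oseen system
\begin{equation}\label{eq:Oseen}
\mu\partial_X\mathsf W_\mu-\hn^2\mathsf W_\mu+\hn\Pi=0,\qquad\hn\cdot\mathsf W_\mu=0.
\end{equation}
Its mean stress $\tau_\mu=[(\mathsf W_\mu\cdot\xi)\mathsf W_\mu^n]=-\frac12\operatorname{Im}(\psi_\mu'\overline{\psi_\mu})$ has the moments
\begin{equation}\label{eq:moments}
\int_0^\infty\tau_\mu\dd Y=\frac{\lambda_2}{8\lambda_1^2(\lambda_1+1)},\qquad\int_0^\infty Y\tau_\mu\dd Y=\frac{3\lambda_2}{16\lambda_1^3(\lambda_1+1)}.
\end{equation}
To check this, use $|\lambda\pm1|^2=2\lambda_1(\lambda_1\pm1)$ and integrate
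\[
|\lambda-1|^2\psi_\mu'\overline{\psi_\mu}=-e^{-2Y}+e^{-(1+\overline\lambda)Y}+\lambda e^{-(1+\lambda)Y}-\lambda e^{-2\lambda_1Y}.
\]

\subsection{The effective slip}
Let $B(t,\sigma,\theta,X)$ be a smooth tangent field with the support properties of a layer term. We assume that it is a trigonometric polynomial in $(\theta,X)$ with zero average in $\theta$. We shall impose the wall velocity $\eps^{-m}B$ in two cases, and define for each a tangent field $\cS(B)(t,\sigma)$.

\paragraph{Quadratic case: $m=1$.} Here $B$ is independent of $X$. Let $Z_{-1}=Z$ be the decaying solution to $\omega\partial_\theta Z=\partial_Y^2Z$ with trace $B$, and let $Z_{-2/3}=Z_{-1/3}=0$. We set
\begin{equation}\label{eq:S2}
\cS(B)=-\int_0^\infty Y\Big\langle\nabla^\Sigma_ZZ-\Big(\int_0^Y\dS Z\dd Y'\Big)\partial_YZ\Big\rangle\dd Y.
\end{equation}

\paragraph{Cubic case: $m=2/3$.} Let $Z_{-1}=0$, and let $Z_{-2/3}$ solve \eqref{eq:cell} with $G=0$, $h=0$, and trace $B$. We assume that
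\begin{equation}\label{eq:noquad}
[Z_{-2/3}^nZ_{-2/3}^\tau]=0.
\end{equation}
Then \eqref{eq:cell} with $G=-(Z_{-2/3}\cdot\hn)Z_{-2/3}$ and $h=0$ has a solution $Z_{-1/3}$ with zero trace and $[Z_{-1/3}]=0$. We set
\begin{equation}\label{eq:S3}
\cS(B)=\int_0^\infty\big\langle Z_{-2/3}^nZ_{-1/3}^\tau+Z_{-1/3}^nZ_{-2/3}^\tau\big\rangle\dd Y.
\end{equation}

\begin{lmm}\label{lem:slip}
Let $b$ be tangential. In both cases, there is a formal solution over $u$ with boundary value
\[
b^\eps=b-\cS(B)+\eps^{-m}B.
\]
In the cubic case, $\widetilde U_0=0$. Each derivative of each term is bounded in terms of $\omega$, $\varphi$, upper and lower bounds for $|I|$, the degree of $B$, and finitely many derivatives of $u$ and $B$.
\end{lmm}
\begin{proof}
The equations with negative indices hold by construction. Let $k\ge0$, and suppose that the velocity terms and the layer pressures of smaller index are known. We arrange that $U_k|_\Sigma+Z_k(0)$ equals $b-\cS(B)$ for $k=0$ and vanishes for $k>0$. All terms will be trigonometric polynomials in $(\theta,X)$, and they will be independent of $X$ in the quadratic case.

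\paragraph{Step 1. Normal velocities.} The divergence equation in \eqref{eq:layer} determines $[Z_k^n]$. We prescribe $U_k\cdot n=-[Z_k^n](0)$ on $\Sigma$, which has zero integral by \eqref{eq:div}. The oscillating part of \eqref{eq:outer} then determines the oscillating part of $p_k$ through a Neumann problem, and hence $\widetilde U_k$. These operations are local in $t$, so $\widetilde U_k$ vanishes near $t_0$ and $t_1$.

For $k=0$, \eqref{eq:div} gives $\av{Z_0^n}=0$, in agreement with $b\cdot n=0$. The field $\widetilde U_0$ is a harmonic gradient. In the cubic case $[Z_0^n]=0$, and thus $\widetilde U_0=0$.

\paragraph{Step 2. The layer.} In the cubic case, the sum in \eqref{eq:layer} contains only indices below $k$. In the quadratic case, its only contribution with index $k$ is $(Z_k^n-Z_k^n(0))\partial_YZ_{-1}$, which is known from Step 1. So \eqref{eq:layer} has the form \eqref{eq:cell}. We solve it with zero trace for the modes in (C1), and with tangential trace $-\widetilde U_k^\tau$ for the oscillating modes in (C2).

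For $k=0$, the last formula in (C2) gives $\av{Z_0^\tau}(0)=-\cS(B)$. Indeed, in the quadratic case $Z_0^n-Z_0^n(0)=-\int_0^Y\dS Z\dd Y'$, and $G_0^\tau$ equals $-\nabla_Z^\Sigma Z$ plus terms that are linear in $Z$ and have zero mean. In the cubic case $G_0=0$, and the tangential mean of the sum in \eqref{eq:layer} is the $Y$-derivative of the integrand in \eqref{eq:S3}.

\paragraph{Step 3. The mean flow.} Consider the $\theta$-average of \eqref{eq:outer} with index $k+2$. For $k=0$ it is solved by $\av{U_0}=u$, because $(\widetilde U_0\cdot\nabla)\widetilde U_0$ is a gradient. For $k>0$ it is the Navier--Stokes system linearized at $u$, with unknown $\av{U_k}$ and a known source. We solve it with zero initial state and boundary value $-\av{Z_k}(0)$. The data are smooth and vanish near $t_0$, so the solution has the same properties.

The stated bounds follow from the standard estimates for these linear problems.
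\end{proof}

\section{Travelling waves: effective blowing and suction}\label{sec:flux}
A \emph{patch} is a coordinate box $\cO\subset\Sigma$ that carries $d-1$ phases with pointwise linearly independent gradients. Every point of $\Sigma$ lies in arbitrarily small patches.

\begin{thrm}\label{thm:flux}
For every patch $\cO$, the class $\cT(\cO)$ tracks $\cA(\cO)$.
\end{thrm}
\begin{proof}
Fix a phase $\varphi$ on $\cO$. We take $\omega=1$, use only integer indices, and consider layer terms that depend on $(\theta,X)$ through $\zeta=\theta+X$. For these, $[Z]=\av Z$.

\paragraph{Step 1. A nonlinear wave.} Let $H^s_\kappa=e^{-\kappa Y}H^s(\mathbb T\times\R_+)$. The operator
\[
(Z,\Pi)\longmapsto\big(\partial_\zeta Z-\hn^2Z+\hn\Pi,\ \hn\cdot Z,\ (Z-\av Z)(0)\big)
\]
maps $H^2_\kappa\times H^1_\kappa$ isomorphically onto the product of $H^0_\kappa\times H^1_\kappa$ with the mean-free part of $H^{3/2}(\mathbb T)$, uniformly for $\kappa\in[\kappa_0/2,\kappa_0]$, if $\kappa_0>0$ is small. Indeed, on mean-free functions this holds for $\kappa=0$ by the Poincar\'e inequality in $\zeta$, the Lax--Milgram lemma, and Stokes regularity. Conjugation with the weight is a perturbation of size $O(\kappa)$. The means are found by integrating from infinity.

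By the implicit function theorem, for small $\alpha\in\R$ there is a solution $W_\alpha=\alpha\mathsf W_1(\zeta,Y)+O(\alpha^2)$ to
\[
\partial_\zeta W-\hn^2W+(W\cdot\hn)W+\hn\Pi=0,\quad\hn\cdot W=0,\quad(W-\av W)(0)=\alpha\cos\zeta\,\xi.
\]
It takes values in the plane spanned by $\xi$ and $n$ and is smooth in $\alpha$. By elliptic regularity, it decays exponentially with all derivatives. For small $\alpha$, we have $\sup Y|W_\alpha|\le c_0$, and the operator linearized at $W_\alpha$ is still an isomorphism.

The averaged equations give $\av{W_\alpha^n}=0$ and $\partial_Y\av{W_\alpha^\tau}=\av{W_\alpha^nW_\alpha^\tau}$. By \eqref{eq:moments},
\[
\int_0^\infty\av{W_\alpha^\tau}\dd Y=-\mathfrak f(\alpha)\xi,\qquad\mathfrak f(\alpha)=c_1\alpha^2+O(\alpha^3),\qquad c_1=\int_0^\infty Y\tau_1\dd Y>0.
\]
The map $\alpha\mapsto\alpha(\mathfrak f(\alpha)/\alpha^2)^{1/2}$ is a local diffeomorphism at zero. Hence there is $\beta_0=\beta_0(D)>0$ such that every $\beta\in C_c^\infty(I^\circ\times\cO)$ with $|\beta|\le\beta_0$ satisfies $\beta^2=\mathfrak f(\alpha)$ for a smooth function $\alpha(t,\sigma)$ that has the same support and is as small as required above.

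\paragraph{Step 2. Changing the normal velocity.} Let $u$ be a flow with boundary value $b\in\cA(\cO)$, and let $\beta,\alpha$ be as in Step 1. We construct a formal solution over $u$ with $Z_{-1}=W_{\alpha(t,\sigma)}$, $U_0=u$, and all outer terms independent of $\theta$.

At the index $k\ge0$, the divergence equation first determines $\av{Z_k^n}$. If $k\ge1$, we next solve \eqref{eq:outer} with index $k+2$ for $U_k$, with zero initial state and boundary value $-\av{Z_k^n}(0)\,n$. This is possible by \eqref{eq:div}. Now \eqref{eq:layer} is the system linearized at $W_\alpha$, with known sources, and we solve it with $(Z_k-\av{Z_k})(0)=0$. Polynomial factors in $Y$ are absorbed by lowering $\kappa$ slightly at each index. All layer terms vanish outside the support of $\beta$.

The boundary value $b^\eps$ belongs to $\cA(\cO)$. By \eqref{eq:div}, its normal component is exactly
\begin{equation}\label{eq:normal}
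b^\eps\cdot n=b\cdot n+\av{Z_0^n}(0)=b\cdot n-\dS(\beta^2\xi).
\end{equation}
By Lemma~\ref{lem:real}, the corresponding flows converge to $u$ in both senses of Definition~\ref{def:track}.

\paragraph{Step 3. Iteration.} As $b$ has zero flux, $b\cdot n=\dS\Phi$ for some $\Phi\in\cT(\cO)$. Expand $\Phi=\sum_i\Phi_i\xi_i$ in the gradients of the phases of $\cO$. If $\chi\in C_c^\infty(I^\circ\times\cO)$ equals one on the support of $\Phi$, then
\begin{equation}\label{eq:squares}
\Phi_i=\Big(\frac{\chi+\Phi_i}2\Big)^2-\Big(\frac{\chi-\Phi_i}2\Big)^2.
\end{equation}
The negative of a phase is a phase. After splitting each square into many equal parts, $\Phi$ is therefore a finite sum of fields $\beta^2\xi$ with $|\beta|\le\beta_0$. We apply Step 2 to these one after another, each time to the flow just obtained. This is allowed because $\beta_0$ does not depend on the flow. By \eqref{eq:normal}, the last boundary value is tangential.
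\end{proof}

\section{Cubic streaming: one continuous actuator}\label{sec:cubic}
\subsection{The slip produced by a ripple}
Let $F(\theta)=\cos\theta+\cos2\theta$, so that $\av F=0$ and $\av{F^3}=3/4$. Given a smooth tangent field $a_0$, a phase $\varphi$, a smooth function $\beta$ with compact support in the domain of $\varphi$, and $g\in C_c^\infty(I^\circ)$, consider
\begin{equation}\label{eq:Bcubic}
B=g(t)F(\theta)\big(a_0(\sigma)+\beta(\sigma)\cos X\,\xi\big).
\end{equation}
Once the fast variables are substituted, this is a function of time multiplied by a function of space.

\begin{lmm}\label{lem:cubic}
The field \eqref{eq:Bcubic} satisfies \eqref{eq:noquad}, and $\cS(B)=g^3\beta^2M^\varphi a_0$. Here $M^\varphi$ is an endomorphism of the tangent space whose matrix in an orthonormal frame starting with $\xi$ depends only on $\omega$, and
\[
M^\varphi\longrightarrow\tfrac3{128}\,\xi\otimes\xi\quad\text{as }\omega\to0.
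\]
\end{lmm}
\begin{proof}
We have $Z_{-2/3}=g(\Theta a_0+\beta W)$, where
\[
\Theta=\sum_{j=1,2}\re\,e^{\mathrm ij\theta-\sqrt{\mathrm ij\omega}\,Y},\qquad W=\frac12\sum_{j=\pm1,\pm2}\mathsf W_{j\omega}(X+j\theta,Y).
\]
Since $\psi_{-\mu}=\overline{\psi_\mu}$, the component $W^\tau$ is proportional to $\cos X$ and $W^n$ is proportional to $\sin X$. This gives \eqref{eq:noquad}.

The part of $Z_{-1/3}$ with $X$-frequencies $\pm1$ is $g^2\beta W^*$, where $W^*$ has zero trace and solves \eqref{eq:cell} with $h=0$ and
\[
G=-(a_0\cdot\xi)\,\Theta\,\partial_XW-W^n\,\partial_Y\Theta\,a_0.
\]
The rest of $Z_{-1/3}$ has $X$-frequencies $\pm2$ and does not contribute to \eqref{eq:S3}. Hence $\cS(B)=g^3\beta^2M^\varphi a_0$ with
\[
M^\varphi a_0=\int_0^\infty\av{W^n(W^*)^\tau+(W^*)^nW^\tau}\dd Y.
\]

Let $\omega\to0$. Then $\Theta\to F$ boundedly and locally uniformly, $\partial_Y\Theta\to0$ uniformly, and $W\to F\mathsf W_0$ in $H^1$. So $G\to-(a_0\cdot\xi)F^2\partial_X\mathsf W_0$ in $L^2$. On the finitely many modes involved, all of $X$-frequency $\pm1$, the problem \eqref{eq:cell} is uniformly coercive down to $\omega=0$. Comparing with the $\mu$-derivative of \eqref{eq:Oseen}, we obtain
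\[
W^*\longrightarrow(a_0\cdot\xi)F^2\,\partial_\mu\mathsf W_\mu|_{\mu=0}\quad\text{in }H^1.
\]
Consequently, $M^\varphi a_0\to\av{F^3}(a_0\cdot\xi)\xi\;\partial_\mu|_{\mu=0}\int_0^\infty\tau_\mu\dd Y$. The last derivative equals $1/32$ by \eqref{eq:moments}.
\end{proof}

For the rest of this section, we fix $\omega>0$ so small that, in operator norm,
\begin{equation}\label{eq:omega}
\big|M^\varphi-\tfrac3{128}\,\xi\otimes\xi\big|\le10^{-3}.
\end{equation}

\subsection{Adding one scale to the actuator}
A \emph{pattern} is a pair $(\chi,\varphi)$, where $\varphi$ is a phase on an open subset of $\Gamma$ and $\chi$ is smooth with compact support in that subset.

The actuator must not depend on the flow, so we need an estimate that is uniform over bounded sets of data. Let $r$ be a large integer, fixed in the next proof. We say that a flow with force $f$ and boundary value $g(t)^3e(\sigma)$, where $g\in C_c^\infty(I^\circ)$, has \emph{size at most $N$} if
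\[
N^{-1}\le|I|\le N,\qquad g=0\text{ on }[t_0,t_0+N^{-1}],\qquad\|u\|_{C(I;L^4)}+\|f\|_{C^r}+\|g\|_{C^r}\le N.
\]

\begin{lmm}\label{lem:scale}
Let $(\chi,\varphi)$ be a pattern, $N\in\mathbb N$, and $a_0\in\cC(\Gamma)$ smooth. Every neighborhood of $a_0$ in $\cC(\Gamma)$ contains an open ball whose elements $a$ have the following property. For each flow $u$ of size at most $N$ with boundary value $g^3\chi^2M^\varphi a_0$, there is a flow $v$ with the same force and initial state, and with boundary value in $\cB(\R a)$, such that
\[
\|(v-u)(t_1)\|_{L^4}+\sup_I\|y(v-u)\|<1/N.
\]
\end{lmm}
\begin{proof}
Fix $\eta>0$ so small that the closed ball of radius $\eta\|\chi\|_\infty$ around $a_0$ lies in the interior of the given neighborhood. Set
\[
a^\eps=a_0+\eta\chi\cos(\varphi/\eps)\,\xi,\qquad\gamma^\eps(t)=(\eta\eps)^{-2/3}g(t)F(\omega t/\eps^2).
\]
Then $\gamma^\eps a^\eps=\eps^{-2/3}B$, where $B$ is given by \eqref{eq:Bcubic} with $\eta^{-2/3}g$ and $\eta\chi$ in place of $g$ and $\beta$. By Lemma~\ref{lem:cubic}, $\cS(B)$ is the boundary value of $u$. Lemmas~\ref{lem:slip} and~\ref{lem:real} thus provide flows $v^\eps$ with boundary value $\gamma^\eps a^\eps$ such that
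\[
\|(v^\eps-u)(t_1)\|_{L^4}+\sup_I\|y(v^\eps-u)\|\le C\eps^{1/3},\qquad\|v^\eps\|_{C(I;L^4)}\le C\eps^{-1}.
\]
Here we apply these lemmas on $[t_0+1/(2N),t_1]$, and set $v^\eps=u$ at earlier times. They involve a fixed number of derivatives of $u$ and $g$. If $r$ is large enough, independently of $N$, $a_0$, and the pattern, then the regularity recalled in Section~\ref{sec:mild} bounds these derivatives uniformly over the flows considered. Therefore one value of $\eps$ gives $C\eps^{1/3}<1/(2N)$ for all of them.

We fix this $\eps$. The functions $\gamma^\eps$ and the norms $\|v^\eps\|_{C(I;L^4)}$ are now bounded uniformly in $u$. By Lemma~\ref{lem:L4}, the boundary value $\gamma^\eps a$ has the required property for all $a$ in a small ball around $a^\eps$.
\end{proof}

\subsection{Generic actuators}
By separability, there is a countable set $\mathcal P$ of patterns such that the matrix fields $\chi^2M^\varphi$ with $(\chi,\varphi)\in\mathcal P$ are uniformly dense among those given by all patterns. For $(\chi,\varphi)\in\mathcal P$ and $N\in\mathbb N$, let $\cG_{\chi,\varphi,N}$ be the union, over all smooth $a_0\in\cC(\Gamma)$, of those balls from Lemma~\ref{lem:scale} that lie within distance $1/N$ of $a_0$. This set is open and dense. By Baire's theorem,
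\[
\cG=\Big(\bigcap_{(\chi,\varphi)\in\mathcal P}\ \bigcap_{N\in\mathbb N}\cG_{\chi,\varphi,N}\Big)\setminus\{0\}
\]
is a dense $G_\delta$ subset of $\cC(\Gamma)$.

\begin{thrm}\label{thm:cubic}
For every $a\in\cG$, there is a patch $\cO\subset\Gamma$ such that $\cB(\R a)$ tracks $\cT(\cO)$.
\end{thrm}
\begin{proof}
Let $\mathcal D$ be the set of fields $\chi^2M^\varphi a$ with $(\chi,\varphi)\in\mathcal P$.

\paragraph{Step 1. One direction.} We show that $\cB(\R a)$ tracks every flow $u$ with boundary value $g^3e$, where $g\in C_c^\infty(I^\circ)$ and $e=\chi^2M^\varphi a\in\mathcal D$. For each $N$, the field $a$ lies in a ball from Lemma~\ref{lem:scale} that belongs to some smooth $a_0^N$ with $\|a-a_0^N\|_\infty\le1/N$. By Lemma~\ref{lem:L4}, the flows $u^N$ with boundary values $g^3\chi^2M^\varphi a_0^N$ exist for large $N$ and converge to $u$ in $C(I;L^4)$. In particular, $u^N$ has size at most $N$ when $N$ is large. It remains to apply Lemma~\ref{lem:scale} to $u^N$.

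\paragraph{Step 2. Successive directions.} Suppose that $I$ is divided into finitely many intervals, on each of which $u$ is a flow as in Step 1. Then $\cB(\R a)$ tracks $u$, by induction on the number of intervals. Indeed, we use Step 1 on the first interval. If the error is small enough, Lemma~\ref{lem:L4} shows that the flow starting from the state reached, with the boundary value of $u$, exists up to $t_1$ and is close to $u$. The induction hypothesis applies to this flow.

\paragraph{Step 3. The directions span.} Choose $\sigma_*\in\Gamma$ with $a(\sigma_*)\ne0$. If $d=2$, let $\varphi_1$ be a phase near $\sigma_*$. If $d=3$, let $\varphi_1,\varphi_2$ be phases whose gradients at $\sigma_*$ make the angles $\pm\pi/4$ with $a(\sigma_*)$. By \eqref{eq:omega}, the fields $M^{\varphi_i}a$ form a continuous frame of the tangent bundle near the closure of a small patch $\cO\subset\Gamma$ containing $\sigma_*$. The closed span of $\mathcal D$ contains $\chi^2M^{\varphi_i}a$ for all $\chi\in C_c^\infty(\cO)$. In view of \eqref{eq:squares}, it contains $\cC(\cO)$.

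\paragraph{Step 4. Fast switching.} Let $u$ be a flow with boundary value $b\in\cT(\cO)$. By Step 3 and Lemma~\ref{lem:L4}, we may replace $b$ by a uniformly close sum $\sum_{j=1}^Jh_j(t)e_j$, with $h_j\in C_c(I^\circ)$ and $e_j\in\mathcal D$. Divide $I$ into $L$ equal cells, and each cell into $J$ equal intervals. Let $g_{j,L}$ consist of one bump inside the $j$-th interval of each cell, all rescaled from a fixed nonnegative bump. We choose their real amplitudes so that $g_{j,L}^3$ and $h_j$ have the same integral over each cell.

As $L\to\infty$, the functions $g_{j,L}^3$ are uniformly bounded and converge weakly-$*$ to $h_j$. Since $\cK(\cdot)e_j\in L^1((0,|I|);L^4)$, it follows that
\[
\cK*(g_{j,L}^3e_j)\longrightarrow\cK*(h_je_j)\quad\text{in }C(I;L^4).
\]
By Lemma~\ref{lem:L4}, the flows with boundary values $\sum_jg_{j,L}^3e_j$ converge to $u$ in $C(I;L^4)$. Each of them is tracked by Step 2.
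\end{proof}

\section{Quadratic streaming: smooth actuators}\label{sec:quadratic}
In this section all tangent fields are smooth, and $\omega=1$.

\subsection{An extension principle}
For tangent fields $a$ and $c$, we define
\begin{gather*}
q(a)=\nabla^\Sigma_aa+2a\dS a,\qquad R(a,c)=a\dS c-c\dS a,\\
Q(a,c)=q(a+c)-q(a)-q(c)=\nabla^\Sigma_ac+\nabla^\Sigma_ca+2a\dS c+2c\dS a,
\end{gather*}
and $\mathfrak s(a+\mathrm ic)=R(a,c)-q(a)-q(c)$.

\begin{lmm}\label{lem:quadratic}
If $B=\sum_{j\ge1}\re(A_je^{\mathrm ij\theta})$ is a finite sum, then \eqref{eq:S2} equals $\sum_j\mathfrak s(A_j)/(4j)$.
\end{lmm}
\begin{proof}
Products of different frequencies have zero mean. So we may take $Z=\re(Ae^{\mathrm ij\theta-\lambda Y})$ with $\lambda=(1+\mathrm i)\sqrt{j/2}$. As $\lambda/\overline\lambda=\mathrm i$, the average in \eqref{eq:S2} is
\[
\tfrac12\re\Big(e^{-\sqrt{2j}\,Y}\,\nabla^\Sigma_{\overline A}A+\mathrm i\big(e^{-\lambda Y}-e^{-\sqrt{2j}\,Y}\big)A\dS\overline A\Big).
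\]
The first moments of $e^{-\sqrt{2j}\,Y}$ and $e^{-\lambda Y}$ are $1/(2j)$ and $-\mathrm i/j$. Hence
\[
\cS(B)=-\frac1{4j}\re\big(\nabla^\Sigma_{\overline A}A+(2-\mathrm i)A\dS\overline A\big)=\frac{\mathfrak s(A)}{4j}.\qedhere
\]
\end{proof}

\begin{lmm}\label{lem:extension}
Let $\cM$ be a linear space of tangent fields that contains $a$, $q(a)$, and $c$. If $e=Q(a,c)$ or $e=R(a,c)$, then $\cB(\cM)$ reproduces $\cB(\cM+\R e)$.
\end{lmm}
\begin{proof}
Let $u$ be a flow with boundary value $b_0+h(t)e$, where $b_0\in\cB(\cM)$. As in \eqref{eq:squares}, write $h=g_+^2-g_-^2$ with $g_\pm\in C_c^\infty(I^\circ)$, and put $\widehat h=g_+^2+g_-^2$. For $L>0$, let
\[
A_\pm=g_\pm(La\mp c/L)\ \text{ if }e=Q(a,c),\qquad A_\pm=g_\pm(La\pm\mathrm ic/L)\ \text{ if }e=R(a,c).
\]
In both cases,
\[
\mathfrak s(A_+)+\mathfrak s(A_-)=he-\widehat h\big(L^2q(a)+L^{-2}q(c)\big).
\]
By Lemma~\ref{lem:L4}, we can fix $L$ so large that the flow $u^L$ with boundary value $b=b_0+he-L^{-2}\widehat h\,q(c)$ exists and is as close to $u$ as we wish.

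To meet the smallness condition of Lemma~\ref{lem:real}, we spread the oscillation over many frequencies, as in \cite[Lemma 2.4]{LLWZ}. Take disjoint sets $\Lambda_+,\Lambda_-\subset\mathbb N$ with $J$ elements each, and let
\[
B=J^{-1/2}\sum_\pm\sum_{l\in\Lambda_\pm}2^{l+1}\re\big(A_\pm e^{\mathrm i4^l\theta}\big).
\]
Then $\cS(B)=\mathfrak s(A_+)+\mathfrak s(A_-)$ by Lemma~\ref{lem:quadratic}, while
\[
Y|Z_{-1}|\le CJ^{-1/2}\sum_{l\in\mathbb N}2^lYe^{-2^lY/\sqrt2}\le C'J^{-1/2}\le c_0
\]
for large $J$. By Lemmas~\ref{lem:slip} and~\ref{lem:real}, the state $u^L(t_1)$ is the limit of the terminal states of flows with boundary values
\[
b-\cS(B)+\eps^{-1}B=b_0+L^2\widehat h\,q(a)+\eps^{-1}B\in\cB(\cM).\qedhere
\]
\end{proof}

\subsection{Construction of the actuators}
Near a point of $\Gamma$, take geodesic parallel coordinates $(r,s)$ centered at that point, in which the metric is $\mathrm dr^2+\varrho^2\mathrm ds^2$. If $d=2$, the variable $s$ is absent and $\varrho=1$. The field $\xi=\partial_r$ satisfies $\nabla^\Sigma_\xi\xi=0$ and $\dS\xi=H$, where $H=\partial_r\log\varrho$.

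Choose a smooth function $m_+\ge0$ with small support that equals $1-r^2-s^2$ near the origin and is less than one away from the origin. Let $\chi(r)$ be a nonincreasing cutoff that equals one near the support of $m_+$ and vanishes shortly beyond it. Let $\widetilde\chi$ be a cutoff with small support that equals one near the origin. We define
\[
\alpha=\frac{\chi(r)}{3\varrho^{2/3}}\int_{-\infty}^r(\varrho^{2/3}m_+)(r',s)\dd r'+\kappa r^3s\widetilde\chi,\qquad m_0=3\partial_r\alpha+2H\alpha,\qquad m_{j+1}=\alpha\partial_rm_j,
\]
where the term with the constant $\kappa$ is omitted if $d=2$. Then $\alpha\in C_c^\infty(\Gamma)$ and $\alpha(0)>0$.

For $\kappa=0$, the difference $m_0-m_+$ is nonpositive and vanishes near the support of $m_+$. So $m_0$ has a unique and nondegenerate global maximum at the origin. This persists for small $\kappa$, because the additional term in $m_0$ equals $\kappa(9r^2s+2Hr^3s)$ near the origin. At the origin,
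\[
\partial_rm_1=-2\alpha,\qquad\partial_sm_1=0,\qquad\partial_sm_2=18\kappa\alpha^2-4\alpha\partial_s\alpha,
\]
and $\alpha,\partial_s\alpha$ do not depend on $\kappa$ there. We fix a small $\kappa$ with $\partial_sm_2(0)\ne0$. Then $(m_1,\dots,m_{d-1})$ are local coordinates near the origin. The actuators are
\begin{equation}\label{eq:actuators}
a_1=\alpha\xi,\qquad a_2=q(a_1)=\alpha m_0\xi,\qquad a_3=r\widetilde\chi\,\partial_s\quad(\text{only if }d=3).
\end{equation}

\subsection{Saturation}
\begin{thrm}\label{thm:saturation}
Let $E=\operatorname{span}\{a_1,\dots,a_d\}$. There is a patch $\cO\subset\Gamma$ such that $\cB(E)$ reproduces $\cT(\cO)$.
\end{thrm}
\begin{proof}
Consider the linear spaces $\cM\supset E$ of smooth tangent fields for which $\cB(E)$ reproduces $\cB(\cM)$. Each boundary value involves finitely many fields, so the union of a chain of such spaces is again one. Let $\cM$ be a maximal element. By Lemmas~\ref{lem:L4} and~\ref{lem:extension}, it contains every smooth uniform limit of its elements, and
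\begin{equation}\label{eq:closed}
a,\ q(a),\ c\in\cM\quad\Longrightarrow\quad Q(a,c),\ R(a,c)\in\cM.
\end{equation}

\paragraph{Step 1. Multipliers.} Let $\mathcal N$ be the space of smooth functions $\beta$, compactly supported in the coordinate neighborhood, such that $\beta\xi\in\cM$. We have
\[
R(a_1,\beta\xi)=(\alpha\partial_r\beta-\beta\partial_r\alpha)\xi,\qquad Q(a_1,\beta\xi)-3R(a_1,\beta\xi)=2m_0\beta\xi.
\]
By \eqref{eq:closed}, the space $\mathcal N$ is invariant under the operator $\alpha\partial_r-\partial_r\alpha$ and under multiplication by $m_0$. The commutator of this operator with multiplication by $m_j$ is multiplication by $m_{j+1}$. So all the $m_j$ preserve $\mathcal N$. As $\alpha\in\mathcal N$, the Weierstrass theorem gives $\Psi(m_0,\dots,m_{d-1})\alpha\in\mathcal N$ for every smooth $\Psi$.

\paragraph{Step 2. Localization.} The maximum point of $m_0$ is unique. Hence there is a cutoff $\Psi_0$ such that $\Psi_0(m_0)$ is supported where $(m_1,\dots,m_{d-1})$ are coordinates and $\alpha>0$, and equals one on a patch $\cO$ containing the origin. For any $\beta\in C_c^\infty(\cO)$, we can then write $\beta/\alpha=\Psi_0(m_0)\Psi_1(m_1,\dots,m_{d-1})$ with $\Psi_1$ smooth. Therefore $C_c^\infty(\cO)\,\xi\subset\cM$.

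\paragraph{Step 3. The second direction when $d=3$.} Let $a=\beta\xi$ with $\beta\in C_c^\infty(\cO)$. By Step 2, both $a$ and $q(a)$ lie in $\cM$. Modulo $C_c^\infty(\cO)\,\xi$, we have
\[
Q(a,a_3)+2R(a,a_3)\equiv\beta\big(\nabla^\Sigma_\xi a_3+\nabla^\Sigma_{a_3}\xi\big).
\]
So the right-hand side lies in $\cM$. At the origin, the field in parentheses equals $\partial_s$. After shrinking $\cO$, it forms a frame together with $\xi$.

In both dimensions, $\cM$ thus contains all smooth tangent fields with compact support in $\cO$. Every element of $\cT(\cO)$ is then a uniform limit of elements of $\cB(\cM)$, and Lemma~\ref{lem:L4} completes the proof.
\end{proof}

\section{Proof of the main results}\label{sec:proof}
\subsection{Unrestricted boundary controls}
We use the following known result. Its two parts are \cite[Proposition 3.3]{HLZZ} and \cite[Lemma 2.2(ii)]{HLZZ}, applied with the drift $\overline u$. For $f=0$, part (a) is due to Liao, L\"u, Wang, and Zhang \cite[Theorem 1.1]{LLWZ}; see also \cite[Theorems 3 and 4]{HLZ}. We write $\mathcal E(I)=H^1(I;L^2)\cap L^2(I;H^2)\cap C(I;H^1)$.

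\begin{thrm}\label{thm:Lions}
Let $\cO\subset\Sigma$ be nonempty and open. Let $\overline u$ be a smooth solution with zero boundary value on a compact interval, let $I=[t_0,t_1]$ be a subinterval, and let $v_0\in V$.
\begin{enumerate}[\rm(a)]
\item There is a solution $u\in\mathcal E(I)$ with the same force as $\overline u$ and with boundary value in $\cA(\cO)$ such that $u(t_0)=\overline u(t_0)+v_0$ and $u(t_1)=\overline u(t_1)$.
\item If $|I|\le1$, the system linearized at $\overline u$ has a solution $z$ with boundary value in $\cA(\cO)$ such that $z(t_0)=v_0$, $z(t_1)=0$, and $\|z\|_{\mathcal E(I)}\le Ce^{C/|I|^4}\|v_0\|_{H^1}$. The constant $C$ is independent of $I$ and $v_0$.
\end{enumerate}
\end{thrm}

\subsection{Conclusion of the main theorems}
Let $a\in\cG$. By Theorems~\ref{thm:flux} and~\ref{thm:cubic}, the class $\cB(\R a)$ tracks $\cA(\cO)$ for some patch $\cO$. By Theorems~\ref{thm:flux} and~\ref{thm:saturation}, the class $\cB(E)$ reproduces $\cA(\cO)$ for some, possibly different, patch $\cO$.

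\paragraph{Step 1. Approximate controllability.} Let $s_j=jT/J$, with $J\ge2$ so large that two conditions hold. First, the uncontrolled solution from $u_0$ is strong on $[0,s_1]$. Second, for $1\le j<J$, the uncontrolled solution $\overline u_j$ with $\overline u_j(s_{j-1})=u_1$ exists on $[s_{j-1},s_{j+1}]$ and stays within $H^1$ distance $\delta/2$ of $u_1$.

Each $\overline u_j$ is smooth on $[s_j,s_{j+1}]$. Applying Theorem~\ref{thm:Lions}(a) successively on these intervals, we obtain a flow on $[0,T]$ with boundary value in $\cA(\cO)$ that leads from $u_0$ to $\overline u_{J-1}(T)$. By Remark~\ref{rem:H1}, its terminal state can be approximated in $H^1$ using boundary values in $\cB(\R a)$, respectively in $\cB(E)$. This proves Theorem~\ref{thm:one}(i) and Theorem~\ref{thm:smooth}.

\paragraph{Step 2. Reaching a trajectory.} Let $T_j=T-T/j$, $I_j=[T_j,T_{j+1}]$, and $x_j=e^{-j^9}$. Suppose that $j$ is large and that we have reached a state $u(T_j)\in V$ with
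\begin{equation}\label{eq:induction}
\|u(T_j)-\overline u(T_j)\|_{H^1}\le x_j.
\end{equation}
Theorem~\ref{thm:Lions}(b), applied on $I_j$ to this difference, gives $z$ with $\|z\|_{\mathcal E(I_j)}\le e^{Cj^8}x_j$. The field $\overline u+z$ solves the Navier--Stokes system up to the residual $(z\cdot\nabla)z$, whose norm in $L^2(I_j\times D)$ is at most $C\|z\|_{\mathcal E(I_j)}^2$. By the standard stability estimate for strong solutions, the flow $v$ with the initial and boundary values of $\overline u+z$ exists on $I_j$ and satisfies
\[
\sup_{I_j}\|v-\overline u\|_{H^1}\le e^{C'j^8}x_j,\qquad\|(v-\overline u)(T_{j+1})\|_{H^1}\le e^{C'j^8}x_j^2\le\tfrac12x_{j+1}.
\]
The constant $C'$ is independent of $j$, so these estimates hold for all $j\ge j_0$, with some $j_0\ge2$.

We track $v$ by a flow $u$ with boundary value $\gamma a$, where $\gamma\in C_c^\infty(I_j^\circ)$. By Remark~\ref{rem:H1}, we can make both $\|(u-v)(T_{j+1})\|_{H^1}$ and $\sup_{I_j}\|y(u-v)\|$ smaller than $x_{j+1}/2$. Then \eqref{eq:induction} holds for $j+1$, and
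\[
\sup_{I_j}\|y(u-\overline u)\|\le Ce^{C'j^8}x_j+x_{j+1}\longrightarrow0\quad\text{as }j\to\infty.
\]
Finally, Theorem~\ref{thm:one}(i) on $[0,T_{j_0}]$ provides \eqref{eq:induction} for $j=j_0$. The controls on the successive intervals join to a function $\gamma\in C^\infty([0,T))$, which proves Theorem~\ref{thm:one}(ii). \qed

\end{document}
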